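# Uniformly bounded representations, decay of matrix coefficients, and the conformal dimension of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction and discussion of the main results
2. Hyperbolic groups and functions of finite energy
3. A random field of directions
4. Construction of the representation
5. The lower bound on the exponent
6. Further remarks and related questions

## 1. Introduction and discussion of the main results

I. *Introduction.* In [Sh], Shalom attached a number $p(\Gamma)$ to a group $\Gamma$. It is the infimum of those $p$ for which some unitary representation has nonzero first cohomology and is *strongly $L^p$*, meaning that the matrix coefficients of a dense subspace lie in $L^{p+\varepsilon}$ for all $\varepsilon>0$. For lattices in $\mathrm{SO}(n,1)$, $n\ge3$, and $\mathrm{SU}(n,1)$, $n\ge2$, he found the values $n-1$ and $2n$, which are the volume growth exponents of the symmetric spaces. His rigidity theorems rest on this agreement between an analytic and a geometric quantity. He went on to ask for other groups whose invariant can be determined, whether it can fail to be an integer, and what happens for hyperbolic groups [Sh, §8.5].

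On the geometric side there is a natural candidate, the Ahlfors regular conformal dimension $Q(\Gamma)$ of the boundary of a hyperbolic group $\Gamma$. For the uniform lattices above it takes the same values [Pa1]. On the analytic side, unitary representations cannot suffice, since many hyperbolic groups have property (T). Shalom's proposal for such groups was to admit uniformly bounded representations, and he conjectured that every hyperbolic group has a proper cocycle in one of them [No, Conjecture 35].

We show that, with uniformly bounded representations, the agreement holds for every hyperbolic group. The conformal dimension, if it is at least 2, is exactly the threshold of integrability for proper cocycles on Hilbert space.

Earlier work reaches either this exponent or Hilbert space, but for general hyperbolic groups not both. Hyperbolic groups act properly and isometrically on $L^p$-spaces for large $p$ [Yu], [Nic], and Bourdon [Bo2] showed that $p>Q(\Gamma)$ is enough. Proper uniformly Lipschitz actions are known on $\ell^1$ [DM] and on $\ell^q$ for $q$ below a threshold [GZ]. On Hilbert space, Lafforgue [La] constructed fixed point free actions whose linear parts have polynomial growth. Boucher and Špakula [BŠ] obtained uniformly bounded representations on Sobolev spaces of small order. Nishikawa [Nis] proved Shalom's conjecture for $\mathrm{Sp}(n,1)$, using Cowling's representations of the Lie group.

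II. *Statement of the main results.* Throughout, $\Gamma$ is a nonelementary hyperbolic group, $|g|$ is word length, and $Q=Q(\Gamma)$. Hilbert spaces are real; complexification changes nothing.

1.1 *Definition.* Let $\pi$ be a representation of $\Gamma$ on a Hilbert space $\mathcal H$ which is *uniformly bounded*, that is, $\sup_g\|\pi(g)\|<\infty$. Call $v\in\mathcal H$ an *$L^p$-vector* if $g\mapsto\langle\pi(g)v,\xi\rangle$ lies in $\ell^p(\Gamma)$ for every $\xi\in\mathcal H$.

A cocycle $b:\Gamma\to\mathcal H$, $b(gh)=b(g)+\pi(g)b(h)$, is an *$L^p$-cocycle* if its values are $L^p$-vectors. It is *proper* if $\|b(g)\|\to\infty$ as $|g|\to\infty$. Let $p_{\rm ub}(\Gamma)$ be the infimum of those $p$ for which some uniformly bounded representation has a proper $L^p$-cocycle.

The $L^p$-vectors take over the role which $K$-finite vectors have for a Lie group.

1.2 THEOREM. *Let $0<p<\infty$. Then $\Gamma$ has a proper $L^p$-cocycle in a uniformly bounded representation on a Hilbert space if and only if $p\ge2$ and $p>Q$. In particular,*
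$$p_{\rm ub}(\Gamma)=\max\{2,Q(\Gamma)\}.$$

The existence half has a more precise form. Let $V$ be the space of finitely supported real functions on $\Gamma$ with sum zero, and let $\pi$ be left translation on $V$.

1.3 THEOREM. *For every $p>\max\{1,Q\}$ there is an inner product on $V$, with completion $\mathcal H$, such that:*

(i) *$\pi$ is uniformly bounded.*

(ii) *The cocycle $b(g)=1_g-1_e$ satisfies $C^{-1}|g|\le\|b(g)\|^2\le C|g|$.*

(iii) *For all $v,\xi\in V$, the coefficient $\langle\pi(g)v,\xi\rangle$ lies in $\ell^p(\Gamma)$. If $p\ge 2$, this holds for all $v\in V$ and $\xi\in\mathcal H$.*

Parts (i) and (ii) contain the assertion of Shalom's conjecture. Our concern is part (iii), which says that the representation can be made strongly $L^p$ for every $p$ above the conformal dimension.

1.4 COROLLARY. *Among hyperbolic groups, $p_{\rm ub}$ is finite and is a quasi-isometry invariant. For uniform lattices in $\mathrm{SO}(n,1)$ $(n\ge3)$, $\mathrm{SU}(n,1)$, $\mathrm{Sp}(n,1)$ $(n\ge2)$ and $F_{4(-20)}$, its values are $n-1$, $2n$, $4n+2$ and $22$. For uniform lattices in Bourdon's right-angled building $I_{m,q}$ $(m\ge5$, $q\ge3)$, its value is*
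$$\max\Big\{2,\;1+\frac{\log(q-1)}{\operatorname{arccosh}\frac{m-2}{2}}\Big\}.$$
*Hence the values of $p_{\rm ub}$ are dense in $[2,\infty)$.*

The invariant of [Sh] asks only for a nonzero cohomology class. For these examples the distinction disappears.

1.5 COROLLARY. *For the lattices in Corollary 1.4, Theorem 1.2 remains true when "proper" is replaced by "not a coboundary".*

III. *The approach.* Seen from a point $y$, a distant point $z$ has one of finitely many local types. Following Lafforgue [La], one can build a Hilbert norm on $V$ by recording the mass of each type, over all $y$ which lie between a base point and the support. If types are defined by distance functions, they may remember the position of $z$ over arbitrarily long distances. A change of base point then costs a factor which grows with the distance.

We use random types instead. Each vertex receives a pointer towards $z$. It computes this pointer from the pointers at a large distance $L$, and rounds the result at random. Two properties make this work.

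- The field of pointers has an exact Markov property with finitely many states. This controls a change of base point away from the segment joining the two base points.
- A discrepancy between two fields survives a step only with a small probability. This controls the segment itself.

The survival probability is bounded by the gradient of the functions used for rounding. These functions are chosen once, with no equivariance required, so any functions of finite $p$-energy will do. This is why the construction reaches the conformal dimension.

Exponential loss of memory along geodesics appears in Mineyev's averaging [Mi], and in the coalescence of first passage geodesics [BT], [BM], which suggested the use of noise. The estimate in §3.III is of the disagreement percolation type [BeM]. The lower bound uses the relation between energy and combinatorial modulus developed in [BK2].

## 2. Hyperbolic groups and functions of finite energy

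I. *Notation.* Let $X=\Gamma$ be the vertex set of a Cayley graph, with the left invariant word metric $d$. Write $B(x,r)$ and $S(x,r)$ for closed balls and spheres, $S_n=S(e,n)$, and $[x,y]$ for the vertex set of a geodesic. The Gromov product $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$ is 1-Lipschitz in $x$ and in $y$, and
$$(x|y)_w+(w|y)_x=d(w,x).\tag{1}$$
Fix an integer $\delta\ge1$ such that geodesic triangles are $\delta$-slim and
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta,\tag{2}$$
$$(x|y)_w\le d(w,[x,y])\le(x|y)_w+\delta.\tag{3}$$
We mostly use (2) in this form: if $(x|z)_w\le c$ and $(x|y)_w>c+\delta$, then $(y|z)_w\le c+\delta$.

For $f:X\to\mathbb R$ put $|\nabla f|(x)=\max_{d(x,y)=1}|f(x)-f(y)|$, and let $\|\nabla f\|_p$ be the $\ell^p$-norm of this function. The letter $C$ denotes constants which may change from line to line.

II. *Three known results.* Fix a visual metric $\varrho(\xi,\eta)\asymp a^{-(\xi|\eta)_e}$ on $\partial X$. By definition, $Q$ is the infimum of the dimensions of the Ahlfors regular metrics quasi-Möbius equivalent to $\varrho$.

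2.1 THEOREM ([El], [BP]; see [BK2, §§1, 3]). *If $p>\max\{1,Q\}$, the continuous functions $f$ on $X\cup\partial X$ with $\|\nabla f\|_p<\infty$ separate the points of $\partial X$.*

Let $\mathcal G_k$ be the cover of $\partial X$ by the open balls of radius $2^{-k}$ centered at a maximal $2^{-k}$-separated set. Given $d_0>0$, call $\sigma:\mathcal G_k\to[0,\infty)$ *admissible* if $\sum_{U\cap\gamma\neq\emptyset}\sigma(U)\ge1$ for every curve $\gamma\subset\partial X$ of diameter at least $d_0$. Let $\operatorname{Mod}_p(k)$ be the infimum of $\sum_U\sigma(U)^p$ over admissible $\sigma$.

2.2 THEOREM (Keith–Kleiner; [Ca], [BK1, §3], [BK2, §2]). *If $\Gamma$ is one-ended, $d_0$ is small enough and $p\ge1$, then $\operatorname{Mod}_p(k)\to0$ if and only if $p>Q$.*

2.3 THEOREM ([CM], applied to the Stallings–Dunwoody decomposition). *If $Q>1$, then $\Gamma$ has a one-ended quasiconvex subgroup of conformal dimension $Q$.*

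III. *Random rounding.* From here to the end of Section 4, fix $p>\max\{1,Q\}$ and put $N=|B(e,8\delta)|$.

2.4 LEMMA. *There are an integer $L\ge20\delta$ and a random map $\theta:S_L\to S_L$ such that always $(\theta(w)|w)_e\ge5\delta$, and such that the numbers*
$$\rho(w)=\mathbb P\big(\theta\text{ is not constant on }S_L\cap B(w,8\delta)\big)$$
*satisfy $N^{p-1}\sum_{w\in S_L}\rho(w)^p\le2^{-p}$.*

*Proof.* Let $Z\subset\partial X\times\partial X$ be the set of limits of pairs $(w_i,w_i')$ with $|w_i|,|w_i'|\to\infty$ and $(w_i|w_i')_e<5\delta$. It is compact and disjoint from the diagonal. By Theorem 2.1 and scaling, there are finitely many continuous functions $f_j$ with $\|\nabla f_j\|_p<\infty$ such that $\max_j|f_j(\xi)-f_j(\eta)|>1$ on $Z$. By compactness, for all large $L$ the same inequality holds for $w,w'\in S_L$ with $(w|w')_e<5\delta$.

Take independent $\tau_j$, uniform in $[0,1]$. Partition $S_L$ according to the values of $(\lfloor f_j+\tau_j\rfloor)_j$, and let $\theta(w)$ be the first element of the class of $w$ in some fixed order. Then $(\theta(w)|w)_e\ge5\delta$.

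Moreover, $\rho(w)$ is at most the sum of the oscillations of the $f_j$ on $B(w,8\delta)$. This sum does not depend on $L$, and as a function of $w$ it belongs to $\ell^p(X)$. So its $\ell^p$-norm on $S_L$ tends to zero. $\square$

Fix such $L$ and $\theta$, and put
$$R=2L,\qquad K=6L.$$

## 3. A random field of directions

I. *Definition of the field.* Order $S_L$, and transport the order to each sphere $S(u,L)$ by left translation. Take independent copies of $\theta$, one for each $u\in X$, and transport them in the same way to random maps $\theta_u:S(u,L)\to S(u,L)$.

For $z\in X$ we define $F_z:X\to X$ by induction on $d(u,z)$. If $d(u,z)<L$, put $F_z(u)=z$. Otherwise let $w_z(u)$ be the first $w\in S(u,L)$ such that $d(w,z)<d(u,z)$ and
$$(F_z(w)|u)_w\le\delta,\tag{4}$$
and put $F_z(u)=\theta_u(w_z(u))$. Condition (4) says that the pointer at $w$ leads away from $u$. The joint law of the fields $F_z$ is $\Gamma$-equivariant.

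3.2 and all later deterministic statements refer to an arbitrary realization of $(\theta_u)$.

3.1 LEMMA. *The field $F_z$ is well defined. For $u,x\in X$ and $c\le2\delta$,*
$$(z|x)_u\le c\ \Rightarrow\ (F_z(u)|x)_u\le c+\delta,\qquad (F_z(u)|x)_u\le c\ \Rightarrow\ (z|x)_u\le c+\delta.\tag{5}$$
*If $d(u,z)\ge L$, then every $w\in S(u,L)$ satisfying* (4) *has $(u|z)_w\le2\delta$, and $w_z(u)$ is the first point of $S(u,L)$ satisfying* (4).

*Proof.* We show by induction that $F_z(u)=z$ or $(F_z(u)|z)_u\ge4\delta$. By (2), this implies (5) at $u$.

Let $d(u,z)\ge L$. The point of $[u,z]$ at distance $L$ from $u$ satisfies (4), by (5) at that point. So $w=w_z(u)$ exists. By (5) at $w$ we have $(u|z)_w\le2\delta$, and hence $(w|z)_u\ge L-2\delta$. Since $(\theta_u(w)|w)_u\ge5\delta$, (2) gives $(F_z(u)|z)_u\ge4\delta$. This completes the induction.

Now (5) holds everywhere. So any $w\in S(u,L)$ satisfying (4) has $(u|z)_w\le 2\delta$, and therefore $d(w,z)\le d(u,z)-L+4\delta<d(u,z)$. $\square$

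II. *Chains.* Call $w$ a *step from $u$ towards $m$* if $d(u,w)=L$ and $(u|m)_w\le3\delta$. By (1), the second condition is equivalent to $(w|m)_u\ge L-3\delta$. A step reduces the distance to $m$ by at least $L-6\delta$.

Two steps $w,w'$ from $u$ towards $m$ satisfy $(w|w')_u\ge L-4\delta$, so $d(w,w')\le8\delta$. In particular there are at most $N$ such steps. A *chain towards $m$* is a sequence $u_0,\dots,u_k$, $k\ge0$, in which each $u_{i+1}$ is a step from $u_i$ towards $m$.

3.2 LEMMA. *In a chain towards $m$, one has $(u_0|m)_{u_i}\le4\delta$ for all $i$, and $d(u_0,u_i)\ge L-10\delta$ for $i\ge1$. The value $F_z(u_0)$ depends only on the maps $\theta_u$ with $u$ on a chain from $u_0$ towards $z$.*

*Proof.* Suppose $(u_0|m)_{u_i}\le4\delta$. Since $(u_{i+1}|m)_{u_i}\ge L-3\delta$, (2) gives $(u_0|u_{i+1})_{u_i}\le5\delta$. Hence
$$d(u_0,u_{i+1})\ge d(u_0,u_i)+L-10\delta,\qquad (u_0|u_i)_{u_{i+1}}\ge L-5\delta.$$
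As $(u_i|m)_{u_{i+1}}\le3\delta$, (2) now gives $(u_0|m)_{u_{i+1}}\le4\delta$.

By Lemma 3.1, $F_z(u)$ is determined by $\theta_u$ and the values of $F_z$ at the steps from $u$ towards $z$. The last assertion follows by induction. $\square$

The next lemma traces a disagreement between two fields back towards their sources.

3.3 LEMMA. *Let $c\ge0$ and $\ell\ge L+c+5\delta$. Let $F=F_z$ and $F'=F_{z'}$ be built from realizations $(\theta_u)$ and $(\theta'_u)$. Let $u_0,m\in X$ satisfy*
$$(u_0|z)_m\le c,\qquad (u_0|z')_m\le c,$$
*and assume that $\theta_u=\theta'_u$ whenever $(u_0|m)_u\le4\delta$ and $d(u,m)>\ell$.*

*If $F(u_0)\ne F'(u_0)$, there is a chain $u_0,\dots,u_k$ towards $m$ with $F(u_k)\neq F'(u_k)$ and with the following property:*

$(*)$ *$d(u_k,m)\le\ell$; and for each $i<k$, $d(u_i,m)>\ell$ and $\theta_{u_i}$ is not constant on the set of steps from $u_i$ towards $m$.*

*Proof.* Suppose the chain has been constructed up to $u=u_i$, with $F(u)\ne F'(u)$ and $d(u,m)>\ell$. By Lemma 3.2 we have $\theta_u=\theta'_u$ and $(u|u_0)_m>\ell-4\delta>c+\delta$. So $(u|z)_m\le c+\delta$ by (2), and $(z|m)_u\ge L$ by (1).

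In particular $d(u,z)\ge L$. The point $w=w_z(u)$ has $(w|z)_u\ge L-2\delta$, hence $(w|m)_u\ge L-3\delta$. Thus $w$ is a step towards $m$. So is the corresponding point $w'$ for $F'$.

Since $\theta_u(w)\neq\theta_u(w')$, the map $\theta_u$ is not constant on the steps, and $w\ne w'$. The earlier of $w,w'$ satisfies (4) for exactly one of the two fields, so the fields differ there. Take this point as $u_{i+1}$. The process stops because the distance to $m$ decreases. $\square$

III. *The probability of a disagreement.* Let $E(u_0,m)$ be the event that some chain from $u_0$ towards $m$ satisfies $(*)$ with $\ell=10L$. Put
$$D(g)=\sum_{u_0\in B(e,R)}\mathbb P\big(E(u_0,g)\big).$$
By equivariance, the event
$$E^*(x,m)=\bigcup_{u_0\in B(x,R)}E(u_0,m)$$
has probability at most $D(x^{-1}m)$.

Apply Lemma 3.3 with a single realization, $c=K+R$ and $\ell=10L$. We obtain:
$$\text{if }(x|z)_m\le K,\ (x|o)_m\le K\text{ and }F_z\ne F_o\text{ somewhere on }B(x,R),\text{ then }E^*(x,m)\text{ occurs.}\tag{6}$$

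3.4 PROPOSITION. *For all $n\ge0$,*
$$\Big(\sum_{|g|\ge n}D(g)^p\Big)^{1/p}\le C\,2^{-n/L}.$$

*Proof.* It suffices to prove this for the function $m\mapsto\mathbb P(E(e,m))$, since $D$ is a finite sum of its translates.

The points of a chain are distinct, and all steps from $u_i$ towards $m$ lie in $B(u_{i+1},8\delta)$. By independence, $\mathbb P(E(e,m))\le\sum_{k\ge0}D_k(m)$, where
$$D_k(m)=\sum\ \prod_{i<k}\rho(u_i^{-1}u_{i+1}),$$
the sum being over the chains $e=u_0,\dots,u_k$ towards $m$ with $d(u_k,m)\le10L$.

There are at most $N^k$ such chains. A given sequence $u_0,\dots,u_k$ occurs for at most $|B(e,10L)|$ points $m$. Hölder's inequality and Lemma 2.4 therefore give
$$\|D_k\|_p^p\le N^{k(p-1)}\,|B(e,10L)|\,\Big(\sum_{w\in S_L}\rho(w)^p\Big)^k\le|B(e,10L)|\,2^{-pk}.$$
As $D_k$ is supported in $B(e,(k+10)L)$, the estimate follows by summing over $k$. $\square$

## 4. Construction of the representation

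I. *The norms.* A *pattern at $y$* is a map $t:B(y,R)\to X$ with $d(u,t(u))\le L$ for all $u$. The number of patterns at $y$ is finite and independent of $y$. Write $F_z[y]$ for the restriction of $F_z$ to $B(y,R)$, which is a pattern. Define
$$\varphi_{y,t}(z)=\mathbb P\big(F_z[y]=t\big).$$

Given a base point $o$, call $t$ *$o$-outward* if $(t(y)|o)_y\le2\delta$. By (5):
$$\text{if }t\text{ is }o\text{-outward and }\varphi_{y,t}(z)>0,\text{ then }(z|o)_y\le3\delta;\tag{7}$$
$$\text{if }y\in[o,z],\text{ then }\sum_{t\ o\text{-outward}}\varphi_{y,t}(z)=1.\tag{8}$$

For $v\in V$ write $v(\varphi)=\sum_zv(z)\varphi(z)$, and set
$$\|v\|_o^2=\sum_{y\in X}\Big(v(y)^2+\sum_{t\ o\text{-outward}}v(\varphi_{y,t})^2\Big),\qquad A_o^v(y)=|v(y)|+\sum_{t\ o\text{-outward}}|v(\varphi_{y,t})|.$$
By (7), $A_o^v$ is finitely supported. So $\|\cdot\|_o$ is a norm coming from an inner product. We have
$$\|v\|_o\le\|A_o^v\|_2\le C\|v\|_o,\qquad A_{go}^{\pi(g)v}(gy)=A_o^v(y),\qquad\|\pi(g)v\|_{go}=\|v\|_o.\tag{9}$$
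Our task is to compare the norms for different base points.

II. *The Markov property.* In this subsection fix $o,x\in X$, a geodesic $I=[o,x]$, and a pattern $s$ at $x$.

4.1 LEMMA. *Let $d(y,I)=K$. Let $t$ be a pattern at $y$ with $(t(y)|x)_y\le\delta$ and $\varphi_{y,t}\not\equiv0$. There is a number $M_{y,t}\in[0,1]$ such that, for all $z\in X$,*
$$\mathbb P\big(F_z[y]=t,\ F_z[x]=s\big)=M_{y,t}\,\varphi_{y,t}(z),$$
$$\mathbb P\big(F_z[y]=t,\ F_o[x]=s\big)=\varphi_{x,s}(o)\,\varphi_{y,t}(z).$$
*Moreover, $|M_{y,t}-\varphi_{x,s}(o)|\le D(x^{-1}y)$.*

*Proof.* By (5), the event $F_z[y]=t$ is empty unless $(x|z)_y\le2\delta$. We consider only such $z$. Let
$$T=\{u: d(u,y)>R,\ (u|x)_y\ge L\},$$
and let $\theta_T$ denote the family $(\theta_u)_{u\in T}$.

(a) *$F_z[y]$ does not depend on $\theta_T$.* Suppose that $u\in T$ lies on a chain from $u_0\in B(y,R)$ towards $z$. Then $u\ne u_0$. By Lemma 3.2, $d(u_0,u)\ge L-10\delta$ and $(u_0|z)_u\le4\delta$.

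From $(u|x)_y\ge L$ and (2) we get $(u|z)_y\le3\delta$, so $(y|z)_u>R-3\delta$. Using (2) again, $(u_0|y)_u\le5\delta$. Hence
$$d(u_0,y)\ge d(u_0,u)+d(u,y)-10\delta>R+L-20\delta\ge R,$$
a contradiction. Now apply the last part of Lemma 3.2.

(b) *$F_o[x]$ depends only on $\theta_T$.* Let $u$ lie on a chain from $u_0\in B(x,R)$ towards $o$. Then $(x|o)_u\le R+4\delta$, so $u$ is within $R+5\delta$ of some $u'\in I$. By (3), $(u'|x)_y\ge K-\delta$. Therefore
$$d(u,y)\ge(u|x)_y\ge K-R-6\delta>R,$$
and $u\in T$.

(c) *If $u_0\in B(x,R)$, $(u_0|y)_u\le4\delta$ and $d(u,y)>R$, then $u\in T$.* Indeed, $(u|u_0)_y>R-4\delta$ and $(u_0|x)_y\ge K-R$, so $(u|x)_y\ge R-5\delta\ge L$. In particular, the event $E^*(x,y)$ depends only on $\theta_T$.

For $u_0\in B(x,R)$, the bound $(u_0|x)_y\ge K-R$ also gives $(u_0|z)_y\le3\delta$. So by (c) we may apply Lemma 3.3 with $m=y$, $c=3\delta$ and $\ell=R$. It shows that two fields which both have pattern $t$ at $y$, and are built from realizations agreeing on $T$, have the same pattern at $x$. This holds even if their sources differ.

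Thus there is an event $\mathcal A$, depending only on $\theta_T$ and not on $z$, such that on $\{F_z[y]=t\}$ we have $F_z[x]=s$ exactly when $\mathcal A$ occurs. Put $M_{y,t}=\mathbb P(\mathcal A)$. The two identities follow from (a), (b) and independence.

Choose $z$ with $\varphi_{y,t}(z)>0$. Subtract the identities and use (6) with $m=y$. This gives
$$|M_{y,t}-\varphi_{x,s}(o)|\,\varphi_{y,t}(z)\le\mathbb P\big(F_z[y]=t,\ E^*(x,y)\big).$$
By (a) and (c), the right side equals $\varphi_{y,t}(z)\,\mathbb P(E^*(x,y))$. $\square$

4.2 PROPOSITION. *For every $v\in V$,*
$$|v(\varphi_{x,s})|\le\sum_{d(y,I)\le K}D(x^{-1}y)\,A_o^v(y).\tag{10}$$
*If $\varphi_{x,s}$ is supported in $\{z:(z|o)_x\le4\delta\}$, then also*
$$|v(\varphi_{x,s})|\le\sum_{d(x,y)\le K+5\delta}A_o^v(y).\tag{11}$$

*Proof.* Order the finite set $\Sigma=\{y:d(y,I)=K\}$. Given $z$, call $y\in\Sigma$ *marked* if $(F_z(y)|x)_y\le\delta$. If $d(z,I)\ge K$, then $[x,z]$ meets $\Sigma$, and by (5) some point is marked.

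We first show that marked points lie close together. A marked point $y$ satisfies $(x|z)_y\le2\delta$ and $K-\delta\le(x|o)_y\le K$. By (2), $(o|z)_y\le3\delta$. The identity
$$d(y,z)=(x|o)_z-(x|o)_y+(x|z)_y+(o|z)_y$$
then places $d(y,z)$ in an interval of length $6\delta$ which does not depend on $y$. Also $(y|x)_z\ge d(y,z)-2\delta$. So two marked points satisfy
$$(y|y')_z\ge\min\{d(y,z),d(y',z)\}-3\delta,$$
which gives $d(y,y')\le12\delta\le R$.

It follows that $y$ is the first marked point exactly when $F_z[y]\in\mathcal T_y$. Here $\mathcal T_y$ consists of the patterns $t$ with $(t(y)|x)_y\le\delta$ and with $(t(y')|x)_{y'}>\delta$ for all earlier $y'\in\Sigma\cap B(y,R)$. This set does not depend on $z$. By (2), each $t\in\mathcal T_y$ is $o$-outward. Discard those $t$ with $\varphi_{y,t}\equiv0$.

Let $\mathcal N_z$ be the event that no point is marked. It is empty unless $d(z,I)<K$. Lemma 4.1 gives
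$$\varphi_{x,s}(z)=\sum_{y\in\Sigma}\sum_{t\in\mathcal T_y}M_{y,t}\,\varphi_{y,t}(z)+\mathbb P\big(\mathcal N_z,\ F_z[x]=s\big),\tag{12}$$
$$\varphi_{x,s}(o)=\sum_{y\in\Sigma}\sum_{t\in\mathcal T_y}\varphi_{x,s}(o)\,\varphi_{y,t}(z)+\mathbb P\big(\mathcal N_z,\ F_o[x]=s\big).$$
By (6) with $m=z$, the last terms of the two lines differ by at most $D(x^{-1}z)$. Subtract, multiply by $v(z)$, and sum over $z$. The constant $\varphi_{x,s}(o)$ on the left contributes nothing, because $v$ has sum zero. With the estimate in Lemma 4.1, this proves (10).

For (11) we use (12) alone, and check that only points near $x$ contribute. If $M_{y,t}\ne0$, there is $z$ with $\varphi_{x,s}(z)>0$ and $(x|z)_y\le2\delta$. Then $(z|o)_x\le4\delta$ and $(y|z)_x\ge K-2\delta$, so $(y|o)_x\le5\delta$. By (1),
$$d(x,y)=(x|o)_y+(y|o)_x\le K+5\delta.$$
If the last term of (12) is nonzero, then $d(x,z)=(x|o)_z+(z|o)_x\le K+4\delta$. $\square$

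III. *Change of base point: Proof of Theorem* 1.3.

4.3 PROPOSITION. *Let $o,o'\in X$, and let $Y$ be the $(K+6\delta)$-neighborhood of $[o,o']$. For all $v\in V$ and $x\in X$,*
$$A_{o'}^v(x)\le C\sum_{d(x,y)\le K+5\delta}A_o^v(y)+C\,1_Y(x)\sum_{y\in Y}D(x^{-1}y)\,A_o^v(y),\tag{13}$$
*where $C$ is independent of $o,o',v,x$.*

*Proof.* Let $s$ be an $o'$-outward pattern at $x$. If $(o|o')_x>4\delta$, then (7) and (2) show that $\varphi_{x,s}$ is supported where $(z|o)_x\le4\delta$, so (11) applies.

Otherwise $d(x,[o,o'])\le5\delta$. Then $[o,x]$ lies within $6\delta$ of $[o,o']$, so $x$ and all the points $y$ in (10) belong to $Y$. Sum over the boundedly many patterns $s$, and add the term $|v(x)|\le A_o^v(x)$. $\square$

Let $\mathcal H$ be the completion of $V$ in the norm $\|\cdot\|_e$.

*Proof of* (i). The first term of (13) is a bounded operator on $\ell^2(X)$, applied to $A_o^v$. The kernel of the second term is at most $C2^{-d(x,y)/L}$, by Proposition 3.4. It is supported on $Y\times Y$, and every ball of radius $r$ contains at most $C(1+r)$ points of $Y$. So its row sums and column sums are bounded independently of $o$ and $o'$.

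Schur's test and (9) give $\|v\|_{o'}\le C\|v\|_o$. Hence $\|\pi(g)v\|_e=\|v\|_{g^{-1}}\le C\|v\|_e$.

*Proof of* (ii). Let $v=1_g-1_e$, $g\ne e$. Then $A_e^v\le3$, and by (7) this function vanishes outside the $4\delta$-neighborhood of $[e,g]$. By (7) and (8), it is at least $1$ at each $y\in[e,g]$ with $|y|>3\delta$. It is also at least $1$ at $g$. Now use (9).

*Proof of* (iii). The definition of the norm embeds $\mathcal H$ in an $\ell^2$-space whose coordinates are grouped by the points $y\in X$. For $\xi\in\mathcal H$, let $\alpha(y)$ be the Euclidean norm of its coordinates at $y$. Then $\|\alpha\|_2=\|\xi\|$, and $\alpha$ is finitely supported if $\xi\in V$. By (9),
$$|\langle\pi(g)v,\xi\rangle|\le\sum_x\alpha(gx)\,A^v_{g^{-1}}(x).$$

Fix $v\in V$, with $A_e^v$ supported in $B(e,r)$. Constants may now depend on $v$. Let $Y_g$ be the $(r+K+6\delta)$-neighborhood of $[e,g^{-1}]$. By (13) we have $A^v_{g^{-1}}\le1_{Y_g}\Delta$, where
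$$\Delta(x)=C\,1_{B(e,\,r+K+5\delta)}(x)+C\sum_{|y|\le r}D(x^{-1}y).$$
The function $\Delta$ does not depend on $g$, and Proposition 3.4 shows that $\sum_n\|\Delta1_{S_n}\|_p<\infty$.

Each set $Y_g\cap S_n$ has at most $C$ elements. Therefore
$$\sum_g\Big(\sum_{x\in Y_g\cap S_n}\alpha(gx)\Delta(x)\Big)^p\le C\sum_{x\in S_n}\Delta(x)^p\sum_g\alpha(gx)^p=C\,\|\Delta1_{S_n}\|_p^p\,\|\alpha\|_p^p.$$
Take $p$-th roots and sum over $n$. The coefficient $\langle\pi(g)v,\xi\rangle$ has $\ell^p$-norm at most $C\|\alpha\|_p$. This is finite if $\xi\in V$, and it is at most $C\|\xi\|$ if $p\ge2$. $\square$

## 5. The lower bound on the exponent

I. *Two reductions.* Let $\pi$ be any uniformly bounded representation of $\Gamma$ on a Hilbert space $\mathcal H$.

5.1 LEMMA. *If $\pi$ has a nonzero $L^p$-vector, then $p\ge2$.*

*Proof.* We may assume $p\ge1$. Let $v$ be the vector. The map $T:\mathcal H\to\ell^p(\Gamma)$, $T\xi(g)=\langle\pi(g)v,\xi\rangle$, is bounded by the closed graph theorem. Choose $\xi$ with $T\xi(e)=1$.

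Given $n$, choose $h_1,\dots,h_n$ so far apart that $|T\xi(h_i^{-1}h_j)|\le1/(2n)$ for $i\ne j$. The vectors $\xi_i=\pi(h_i^{-1})^*\xi$ are bounded independently of $n$, and $T\xi_i(g)=T\xi(h_i^{-1}g)$.

For every choice of signs, $\sum\pm T\xi_i$ has absolute value at least $\frac12$ at each $h_j$. For some choice of signs, $\|\sum\pm\xi_i\|\le C\sqrt n$. Hence $n^{1/p}\le C\sqrt n$ for all $n$. $\square$

Now let $b$ be an $L^p$-cocycle, $p\ge2$, and put $f_\xi(g)=\langle b(g),\xi\rangle$. For a generator $h$ we have $f_\xi(gh)-f_\xi(g)=\langle\pi(g)b(h),\xi\rangle$. So the closed graph theorem gives
$$\|\nabla f_\xi\|_p\le C\|\xi\|.\tag{14}$$
Also $\|b(x)-b(y)\|\ge C^{-1}\|b(x^{-1}y)\|$. Taking $\xi$ proportional to $b(x)-b(y)$, we see that if $b$ is proper, then
$$\sup\{f(x)-f(y):\|\nabla f\|_p\le1\}\longrightarrow\infty\quad\text{as }d(x,y)\to\infty.\tag{15}$$

II. *Energy and modulus.*

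5.2 PROPOSITION. *If $\Gamma$ is one-ended and* (15) *holds for some $p>1$, then $p>Q$.*

*Proof.* Fix $d_0$ as in Theorem 2.2. For $\zeta\in\partial X$, let $\zeta_i\in S_i$ be the vertices of a geodesic ray from $e$ to $\zeta$. Let $\operatorname{Sh}(w)$ be the closed set of endpoints of rays from $e$ through $w$. We use the following standard properties of the visual metric.

- $\operatorname{diam}\operatorname{Sh}(w)\le Ca^{-|w|}$, and each boundary point lies in boundedly many shadows of points of any one sphere.
- If $\varrho(\zeta,\zeta')$ is at most a fixed multiple of $a^{-i}$, then $d(\zeta_i,\zeta'_i)$ is bounded.
- There is $C_0$ such that $\varrho(\zeta,\zeta')\ge d_0$ implies $d(\zeta_i,\zeta_i')\ge2i-C_0$.

*Step 1: a ray of bounded variation to each curve.* We claim that there is a constant $\Lambda$ with the following property. Let $\gamma$ be a curve of diameter at least $d_0$, let $\xi\in\gamma$, let $a^{-j}<d_0/2$, and let $\|\nabla f\|_p\le1$. Then some $\zeta\in\gamma$ satisfies
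$$|f(\zeta_i)-f(\xi_j)|\le\Lambda\quad\text{for all }i\ge j.$$

For $r\in[0,a^{-j}]$ take the first point of $\gamma$ at distance $r$ from $\xi$. Push normalized Lebesgue measure forward under this Borel map. We get a probability measure $\nu$ on $\gamma$ with $\nu(Z)\le a^j\operatorname{diam}Z$ for every Borel set $Z$. With $1/p+1/p'=1$, Hölder's inequality gives
$$\int\sum_{i\ge j}\sum_{w\in S_i}|\nabla f|(w)\,1_{\operatorname{Sh}(w)}\,d\nu\le\sum_{i\ge j}\Big(\sum_{w\in S_i}\nu(\operatorname{Sh}(w))^{p'}\Big)^{1/p'}\le C\sum_{i\ge j}a^{(j-i)/p}.$$
The right side is independent of $j$. So some $\zeta\in\gamma$ with $\varrho(\zeta,\xi)\le a^{-j}$ has $\sum_{i\ge j}|\nabla f|(\zeta_i)\le C$. Since $d(\zeta_j,\xi_j)$ is bounded and $|\nabla f|\le1$, the claim follows.

*Step 2: finitely many functions detect all curves.* By (15), we can fix $j$ with $a^{-j}<d_0/2$ and with the following property. For each pair $x,y\in S_j$ with $d(x,y)\ge2j-C_0$, there is $f$ with $\|\nabla f\|_p\le1$ and $f(x)-f(y)\ge2\Lambda+1$. Choose one such function for each pair, and call this finite family $\mathcal F$.

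Let $\gamma$ have diameter at least $d_0$. Apply Step 1 at two of its points at distance at least $d_0$. We obtain $f\in\mathcal F$ and $\zeta,\zeta'\in\gamma$ with
$$f(\zeta_i)-f(\zeta_i')\ge1\quad\text{for all }i\ge j.\tag{16}$$

*Step 3: admissible functions of small mass.* For large $k$, choose $i\ge j$ with $a^{-i}\asymp2^{-k}$. For $U\in\mathcal G_k$, let $w_U\in S_i$ lie on a ray to the center of $U$. Since $\partial X$ is doubling, the map $U\mapsto w_U$ has fibers of bounded size. There is $C_1$, independent of $k$, such that $d(w_U,w_{U'})\le C_1$ when $U\cap U'\ne\emptyset$, and $d(w_U,\zeta_i)\le C_1$ when $\zeta\in U$. Define
$$\sigma(U)=\sum_{f\in\mathcal F}\operatorname{osc}_{B(w_U,C_1)}f.$$

The points $\zeta,\zeta'$ in (16) are joined by a sequence of distinct members of $\mathcal G_k$ which meet $\gamma$, with consecutive members intersecting. Telescoping $f$ along this sequence shows that $\sigma$ is admissible. On the other hand,
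$$\sum_U\sigma(U)^p\le C\sum_{f\in\mathcal F}\ \sum_{|w|\ge i-C_1}|\nabla f|(w)^p,$$
which tends to $0$ as $k\to\infty$. Thus $\operatorname{Mod}_p(k)\to0$, and $p>Q$ by Theorem 2.2. $\square$

III. *Proofs of Theorem* 1.2 *and of the corollaries.*

*Proof of Theorem* 1.2. If $p\ge2$ and $p>Q$, Theorem 1.3 provides a proper $L^p$-cocycle.

Conversely, let $b$ be a proper $L^p$-cocycle. Lemma 5.1 gives $p\ge2$, so we may assume $Q\ge2$. Restrict $b$ to the subgroup given by Theorem 2.3. The restriction is again a proper $L^p$-cocycle, so (15) holds for that subgroup. Proposition 5.2 gives $p>Q$. $\square$

*Proof of Corollary* 1.4. Conformal dimension is finite and is a quasi-isometry invariant. Its values were computed by Pansu [Pa1] for the symmetric spaces and by Bourdon [Bo1] for the buildings. Density follows from the displayed formula, by taking $m$ large and varying $q$. $\square$

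*Proof of Corollary* 1.5. For these groups, the first $\ell^p$-cohomology vanishes when $1<p\le Q$ ([Pa2], [BP]). That is, every $f$ with $\|\nabla f\|_p<\infty$ differs from a constant by a function in $\ell^p$.

Let $b$ be a nonzero $L^p$-cocycle. Then $p\ge2$ by Lemma 5.1. Suppose $p\le Q$. Since $\Gamma$ is nonamenable, $\|f\|_p\le C\|\nabla f\|_p$ for all $f\in\ell^p(\Gamma)$. With (14), this gives
$$|\langle b(g),\xi\rangle|=|f_\xi(g)-f_\xi(e)|\le C\|\xi\|.$$
So $b$ is bounded. The associated affine action is isometric for the equivalent norm $\sup_g\|\pi(g)\,\cdot\,\|$, so it has a fixed point by the Ryll-Nardzewski theorem. Hence $b$ is a coboundary.

In the other direction, a proper cocycle is never a coboundary. $\square$

## 6. Further remarks and related questions

6.1. Our results settle the uniformly bounded version of the questions on hyperbolic groups in [Sh, §8.5]. They do not compute the unitary invariant $p(\Gamma)$ for any new group. It would be interesting to know for which hyperbolic groups the representation in Theorem 1.2 can be chosen unitary for all $p>\max\{2,Q\}$. The case of cubulated hyperbolic groups is a natural place to start.

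6.2. Let $p_0$ be the infimum of those $p$ for which the first $\ell^p$-cohomology of $\Gamma$ is nonzero. The proof of Corollary 1.5 shows that, for any nonelementary hyperbolic group, the threshold for $L^p$-cocycles which are not coboundaries lies between $\max\{2,p_0\}$ and $\max\{2,Q\}$. There are groups with $p_0<Q$ [BK2]. We do not know whether the threshold is always $\max\{2,p_0\}$.

6.3. The lower bound in Theorem 1.2 uses that a value of the cocycle has $\ell^p$ coefficients against *every* vector, since this is what gives (14). We do not know whether a dense set of vectors would suffice. Theorem 1.3 provides the stronger property, so this question does not affect the existence half.

6.4. Schur's test applies to (13) on every $\ell^q$. Replacing squares by $q$-th powers in §4.I therefore gives, for each $1\le q<\infty$, a uniformly bounded representation on a subspace of $\ell^q$ with $\|b(g)\|\asymp|g|^{1/q}$. Our bound on $\sup_g\|\pi(g)\|$ grows with $L$. How large must the best possible bound be as $p$ decreases to $Q$?

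## References

[BM] R. Basu and M. Mj, First passage percolation on hyperbolic groups, *Adv. Math.* 408 (2022).

[BT] I. Benjamini and R. Tessera, First passage percolation on a hyperbolic graph admits bi-infinite geodesics, *Electron. Commun. Probab.* 22 (2017).

[BeM] J. van den Berg and C. Maes, Disagreement percolation in the study of Markov fields, *Ann. Probab.* 22 (1994).

[BŠ] K. Boucher and J. Špakula, Sobolev spaces and uniform boundary representations, arXiv:2306.09999.

[Bo1] M. Bourdon, Immeubles hyperboliques, dimension conforme et rigidité de Mostow, *Geom. Funct. Anal.* 7 (1997).

[Bo2] M. Bourdon, Cohomologie et actions isométriques propres sur les espaces $L_p$, in *Geometry, Topology, and Dynamics in Negative Curvature*, Cambridge Univ. Press, 2016.

[BK1] M. Bourdon and B. Kleiner, Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups, *Groups Geom. Dyn.* 7 (2013).

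[BK2] M. Bourdon and B. Kleiner, Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces, *Groups Geom. Dyn.* 9 (2015).

[BP] M. Bourdon and H. Pajot, Cohomologie $\ell_p$ et espaces de Besov, *J. Reine Angew. Math.* 558 (2003).

[Ca] M. Carrasco Piaggio, On the conformal gauge of a compact metric space, *Ann. Sci. Éc. Norm. Supér.* 46 (2013).

[CM] M. Carrasco and J. Mackay, Conformal dimension of hyperbolic groups that split over elementary subgroups, *Invent. Math.* 227 (2022).

[DM] C. Druţu and J. Mackay, Actions of acylindrically hyperbolic groups on $\ell^1$, preprint, 2023.

[El] G. Elek, The $\ell_p$-cohomology and the conformal dimension of hyperbolic cones, *Geom. Dedicata* 68 (1997).

[GZ] C. Gartland and T. Zheng, Uniformly Lipschitz hyperbolic group actions on $\ell^p$, arXiv:2609.30583.

[La] V. Lafforgue, Un renforcement de la propriété (T), *Duke Math. J.* 143 (2008).

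[Mi] I. Mineyev, Straightening and bounded cohomology of hyperbolic groups, *Geom. Funct. Anal.* 11 (2001).

[Nic] B. Nica, Proper isometric actions of hyperbolic groups on $L^p$-spaces, *Compos. Math.* 149 (2013).

[Nis] S. Nishikawa, $\mathrm{Sp}(n,1)$ admits a proper 1-cocycle for a uniformly bounded representation, arXiv:2003.03769.

[No] P. Nowak, Group actions on Banach spaces, in *Handbook of Group Actions* II, International Press, 2015.

[Pa1] P. Pansu, Dimension conforme et sphère à l'infini des variétés à courbure négative, *Ann. Acad. Sci. Fenn. Ser. A I Math.* 14 (1989).

[Pa2] P. Pansu, Cohomologie $L^p$ des variétés à courbure négative, cas du degré 1, *Rend. Sem. Mat. Univ. Politec. Torino*, special issue (1989).

[Sh] Y. Shalom, Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group, *Ann. of Math.* 152 (2000).

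[Yu] G. Yu, Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces, *Geom. Funct. Anal.* 15 (2005).
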